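# The critical temperature of the planar Kac–Ising model and the critical point of $\Phi^4_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Ising model on $\mathbb Z^2$ with a Kac interaction of positive type and range $R$. We prove that its critical inverse temperature is $1+(2\pi)^{-1}R^{-2}\log R+\mathrm{const}\cdot R^{-2}+o(R^{-2})$, where the constant is an explicit term plus the critical point of the $\Phi^4_2$ field theory. The rescaled spontaneous magnetization converges as well. The proof exchanges the near-critical scaling limit with the limits of infinite volume and zero field.

## 1 Introduction

**The model.** Let $\mathcal J:\mathbb R^2\to[0,\infty)$ be an even, compactly supported $C^2$ function with nonnegative Fourier transform, such that
$$\int \mathcal J=1,\qquad \int x_ix_j\,\mathcal J(x)\,dx=2\delta_{ij}.$$
The convolution square of a radial bump function, suitably rescaled, is an example. For $x\in\mathbb Z^2$, set $J(x)=\mathcal J(x/R)/\sum_y\mathcal J(y/R)$. The *Kac–Ising model* gives to spins $\sigma_x=\pm1$ the weight
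$$\exp\Big(\frac\beta2\sum_{x,y}J(x-y)\sigma_x\sigma_y+H\sum_x\sigma_x\Big).$$
Let $m_R^*(\beta)$ be its spontaneous magnetization and $\beta_c(R)=\inf\{\beta:m^*_R(\beta)>0\}$.

**The mean-field and near-critical regimes.** Cassandro and Presutti [CP96] and Bovier and Zahradník [BZ97] proved that $\beta_c(R)$ tends to the mean-field value $1$. The error in [BZ97] is a small power of $1/R$. Cassandro, Marra and Presutti [CMP95] proved a lower bound $\beta_c(R)\ge1+cR^{-2}\log R$ and connected this shift with Euclidean field theory. Renormalization group arguments and simulations predict that this is the true order [LBB96].

Mourrat and Weber [MW17] identified a window of width $R^{-2}$ around the shifted temperature in which the Glauber dynamics, on a torus of side of order $R^2$, converges to the dynamical $\Phi^4_2$ model. Hairer and Iberti [HI18] obtained the convergence of the Gibbs measure. These finite-volume results do not say whether the phase transition takes place in the window. To our knowledge, even the bound $\beta_c(R)\le 1+CR^{-2}\log R$ was open.

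**Main statement.** Let $\varphi$ be the Gaussian free field of mass $1$ on $\mathbb R^2$, and let $P_{a,h}(t)=\frac1{12}t^4-\frac a2t^2-ht$. The pressure of $\Phi^4_2$ is
$$F(a,h)=\lim_{L\to\infty}\frac1{L^2}\log\mathbb E\exp\Big(-\int_{[0,L]^2}:\!P_{a,h}(\varphi)\!:\Big).\tag{1.1}$$
Its spontaneous magnetization $m(a)$ is the right derivative of $F(a,\cdot)$ at $0$. Its critical point is $a_c=\inf\{a:m(a)>0\}$, a finite number. Put
$$\kappa=\sum_{n\ge1}\Big(\mathcal J^{*n}(0)-\frac1{4\pi n}\Big),\qquad \beta_R(a)=1+\frac{\log R}{2\pi R^2}+\frac{\kappa-1+a}{R^2}.$$

**Theorem 1.1.** *As $R\to\infty$, $\ \beta_c(R)=\beta_R(a_c)+o(R^{-2})$.*

The plan comes from Duminil-Copin's proof that the Wulff crystal of site percolation on the triangular lattice becomes round at criticality [DC13]. One reads an infinite-volume quantity at a single large scale of the near-critical scaling limit. One then passes to all larger scales by inequalities whose total loss is small, uniformly in the mesh.

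Here the scale is set by a small magnetic field, and the main work is to find such inequalities. We show that the field can be lowered from $h$ to $h^{5/4}$ at the price of a polynomially small change of temperature, uniformly in $R$.

**Spontaneous magnetization.** The same argument describes the ordered side of the window.

**Theorem 1.2.** *If $m$ is continuous at $a$, then $R\,m_R^*(\beta_R(a))\to m(a)$.*

**Open questions.** The sign of the Fourier transform of $\mathcal J$ is used in Proposition 2.1 and Lemma 2.3. We expect that this assumption can be removed, but we do not prove it. One may also ask for the analogous theorem in dimension three, with $\Phi^4_3$ in place of $\Phi^4_2$.

**Notation.** Throughout, $R$ is large and the constants $c,C$ do not depend on it. We ignore roundings. We also write $J$ for the convolution operator, and $J_n=J^{*n}$. Taylor expansion and summation by parts give, for $p\in[-\pi,\pi]^2$,
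$$0\le\hat J(p)\le\frac1{1+cR^2|p|^2},\qquad 1-\hat J(p)=R^2|p|^2\big(1+O(R^{-1}+R^2|p|^2)\big).\tag{1.2}$$
Fourier inversion and Hoeffding's inequality then give the usual random walk estimates
$$nR^2J_n(x)=\frac{e^{-|x|^2/(4nR^2)}}{4\pi}+O\Big(\frac1n+\frac1R\Big),\qquad nR^2J_n(x)\le Ce^{-c|x|^2/(nR^2)}.\tag{1.3}$$
Let $b=1-R^{-2}$, $g=\sum_{n\ge1}b^nJ_n$ and $c_R=R^2g(0)$. By (1.3),
$$\|g\|_2\le C,\qquad c_R=\tfrac1{2\pi}\log R+\kappa+o(1).$$
We parametrize the model by
$$\beta(a)=b\big(1+(c_R+a)R^{-2}\big)=\beta_R(a+o(1)),\qquad H=hR^{-3}.$$
For $h>0$, let $M_R(a,h)=R\langle\sigma_0\rangle$ in infinite volume. Set $M_R(a,0)=R\,m^*_R(\beta(a))$.

### 1.1 Two kinds of input

The first input concerns the continuum theory; see [Sim74] for background.

**Theorem 1.3.** *(i) [GRS76] The limit (1.1) exists. It is unchanged if $\varphi$ is replaced by the free field of mass $1$ on $[0,L]^2$ with periodic or Dirichlet boundary conditions, Wick ordered with respect to its own covariance.*

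*(ii) [GJS74, GJS75] One has $m(a)=0$ if $-a$ is large, and $m(a)>0$ if $a$ is large.*

After a change of mass and Wick ordering, the two cases of (ii) are the weak and strong coupling regimes of those papers.

The second input consists of correlation inequalities. We regard the field as a coupling to a ghost vertex $\mathfrak g$ with spin $+1$. We use freely the Griffiths and GHS inequalities, the Lee–Yang theorem, and the switching lemma for random currents [Aiz82]. We also need the following facts.

- [Leb77] If $\langle\cdot\rangle'$ is obtained from a finite ferromagnet $\langle\cdot\rangle$ by lowering the field to a nonnegative value, then
$$\langle\sigma_S\rangle-\langle\sigma_S\rangle'\ge\big|\langle\sigma_S\sigma_T\rangle\langle\sigma_T\rangle'-\langle\sigma_S\sigma_T\rangle'\langle\sigma_T\rangle\big|.\tag{1.4}$$
- [New75] In a finite ferromagnet without field, if $X$ is the centered Gaussian vector with covariance $\langle\sigma_u\sigma_v\rangle$, then
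$$\langle\sigma_{v_1}\cdots\sigma_{v_{2k}}\rangle\le\mathbb E[X_{v_1}\cdots X_{v_{2k}}].\tag{1.5}$$
- [DCT16] For $\beta\ge\beta_c(R)$,
$$m_R^*(\beta)^2\ge1-\beta_c(R)^2/\beta^2.\tag{1.6}$$

Finally, let $Y_v$ be the local field at $v$, that is, the sum of the other spins (ghost included) weighted by their couplings to $v$. For $o\ne v$, with $o=\mathfrak g$ allowed,
$$\langle\sigma_o\sigma_v\rangle\le\langle\sigma_oY_v\rangle,\qquad\langle\sigma_v\rangle\ge\big(1-\langle Y_v^2\rangle\big)\langle Y_v\rangle.\tag{1.7}$$
To see this, replace $\sigma_v$ by its conditional mean $\tanh Y_v$. Given the Fortuin–Kasteleyn clusters, $\sigma_oY_v$ is a nonnegative constant plus a symmetric variable. Hence $\langle\sigma_of(Y_v)\rangle\ge0$ for every odd nondecreasing $f$. Apply this to $t-\tanh t$ and to $\tanh t-t+t^3/3$, and use the GHS bound $\langle Y_v^3\rangle\le3\langle Y_v^2\rangle\langle Y_v\rangle$. The second inequality in (1.7) is a version of the first-order skeleton bound of [BFS83].

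## 2 Proof of Theorems 1.1 and 1.2

Let $Z_N$ be the partition function on the torus $\mathbb T$ of side $N$, divided by $2^{N^2}$. With $J_n$ the kernel on $\mathbb Z^2$, define
$$F_{R,N}(a,h)=\frac{R^4}{N^2}\log Z_N-\frac{R^4}2\sum_{n\ge1}\frac{b^n}nJ_n(0)-\frac{c_R^2}4-\frac{ac_R}2,$$
and $F_R=\lim_NF_{R,N}$. These functions are convex, and
$$\partial_hF_{R,N}=R\langle\sigma_0\rangle,\qquad 2\partial_aF_{R,N}=bR^2\sum_xJ(x)\langle\sigma_0\sigma_x\rangle-c_R.\tag{2.1}$$
The theorems follow from two propositions.

**Proposition 2.1.** *For all $a$ and $h$, $F_R(a,h)\to F(a,h)$ as $R\to\infty$.*

**Proposition 2.2.** *Let $A>1$ and $\mu>0$. There exist $h_*,R_*>0$ such that for $R\ge R_*$, $|a|\le A-1$ and $0<h\le h_*$,*
$$M_R(a,h)\ge\mu\quad\Longrightarrow\quad M_R\big(a+h^{1/30},h^{5/4}\big)\ge M_R(a,h)-h^{1/30}.$$

**Proof of Theorems 1.1 and 1.2.** By convexity,
$$M_R(a,0)\le\frac{F_R(a,h)-F_R(a,0)}h\le M_R(a,h).$$
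The middle term is nondecreasing in $a$ by Griffiths' inequality. Proposition 2.1 therefore shows that $m$ is nondecreasing and that, for every $h>0$,
$$\limsup_RM_R(a,0)\le m(a)\le\liminf_RM_R(a,h).\tag{2.2}$$

Suppose $m(a)>0$, and let $0<\delta<\min\{1,m(a)/4\}$. Take $A=|a|+2$ and $\mu=m(a)/2$. Choose $h_0\le h_*$ so small that the sequence $h_{j+1}=h_j^{5/4}$ satisfies $\sum_jh_j^{1/30}\le\delta$. For large $R$, (2.2) gives $M_R(a,h_0)\ge m(a)-\delta$. We can then apply Proposition 2.2 indefinitely, with $R$ fixed, and get $M_R(a+\delta,h_j)\ge m(a)-2\delta$ for all $j$. Thus
$$M_R(a+\delta,0)\ge m(a)-2\delta\quad\text{for all large }R.\tag{2.3}$$
By monotonicity, (2.2) and (2.3) give Theorem 1.2. Moreover, (2.3) shows that for each $a>a_c$, $\beta_c(R)\le\beta(a)$ when $R$ is large.

Now let $a<a'<a_c$. If $\beta_c(R)\le\beta(a)$ along a sequence $R\to\infty$, then (1.6) gives $\liminf M_R(a',0)^2\ge2(a'-a)$ along this sequence. This contradicts (2.2), since $m(a')=0$. $\square$

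### 2.1 Convergence of the pressure

**Proof of Proposition 2.1.** *Step 1: a Gaussian representation.* Let $N=LR^2$ with $L\ge1$. Since $\hat J\ge0$, there is a centered Gaussian field $\psi$ on $\mathbb T$ with covariance $bJ$, and
$$Z_N=\mathbb E\prod_x\cosh\big(\sqrt{\beta/b}\,\psi_x+H\big).$$
Tilting the law of $\psi$ by $\exp(\frac12\sum\psi_x^2)$ and writing $\phi=R\psi$, we obtain
$$Z_N=\det(1-bJ)^{-1/2}\,\mathbb E\exp\Big(R^{-4}\sum_xW(\phi_x)\Big),$$
where $\phi$ now has covariance $R^2bJ(1-bJ)^{-1}$ and
$$W(t)=R^4\log\cosh\big(\sqrt{\beta/b}\;t/R+H\big)-R^2t^2/2.$$
We have $|\log\cosh u-\frac{u^2}2+\frac{u^4}{12}|\le Cu^6$ and $\log\cosh u\le\frac{u^2}2-c\min\{u^2,u^4\}$. These give, for all real $t$,
$$W(t)=-\frac{t^4}{12}+\frac{c_R+a}2t^2+ht+e(t),\quad|e(t)|\le\frac CR(1+t^6),\quad W(t)\le C\log^2R.\tag{2.4}$$

The variance of $\phi_x$ is $c_R+d$, where $d$ comes from walks winding around the torus. By (1.3), $0\le d\le Ce^{-cL}$. Likewise, in $-\log\det(1-bJ)=\sum_nb^n\operatorname{tr}(J^n)/n$, winding walks contribute at most $CL^2e^{-cL}$. The polynomial in (2.4) equals
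$$-:\!P_{a-d,h}(t)\!:+\tfrac14(c_R+a)^2-\tfrac14(a-d)^2,$$
with Wick ordering relative to the variance of $\phi_x$. Consequently,
$$F_{R,N}=L^{-2}\log\mathbb Ee^{-V}+O(e^{-cL}),\qquad V=R^{-4}\sum_x\big(:\!P_{a-d,h}(\phi_x)\!:-\,e(\phi_x)\big).\tag{2.5}$$

*Step 2: the upper bound.* We first check that $F_R\le F_{R,N}$, a special case of Ruozzi's covering inequality [Ruo12]. Write a configuration on a torus doubled in one direction as a pair $(\sigma,\sigma')$, and set $\sigma^\pm=(\sigma\pm\sigma')/2$. Compared with two independent tori, the only change is the sign of the terms $\sigma^-_x\sigma^-_y$ across the seam. Given $\sigma^+$, the nonzero $\sigma^-_x$ form an Ising model without field. Expanding the exponential shows that its partition function is largest when all couplings are nonnegative. Doubling in both directions gives $Z_{2N}\le Z_N^4$, and the claim follows by iteration.

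Fix $L$, and pass to a subsequence along which $d$ converges as $R\to\infty$. We use Nelson's argument (see [Sim74]). The covariance of $\phi$ is
$$\Gamma(x)=L^{-2}\sum_k\hat\Gamma(k)e^{ik\cdot x/R^2},\qquad\hat\Gamma(k)=\frac{R^{-2}\,b\hat J(k/R^2)}{1-b\hat J(k/R^2)},$$
where $k\in\frac{2\pi}L\mathbb Z^2\cap(-\pi R^2,\pi R^2]^2$. By (1.2), $\hat\Gamma(k)\le C/(1+|k|^2)$ and $\hat\Gamma(k)\to1/(1+|k|^2)$.

For $2\le K\le R$, keep only the modes $|k|\le K$. Let $\Gamma_K$ be the resulting covariance, and let $V_K$ be the corresponding Wick polynomial, without the term $e$. For the measure $R^{-4}\sum_x$, the Hausdorff–Young inequality gives $\|\Gamma\|_4\le C$ and $\|\Gamma-\Gamma_K\|_4\le CK^{-1/2}$. The truncation changes the integrated Wick power of order $j\le4$ by a variable of variance
$$j!\,R^{-8}\sum_{x,y}(\Gamma^j-\Gamma_K^j)(x-y)\le CK^{-1/2}.$$
Hypercontractivity and (2.4) now give, for $q\ge2$,
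$$\|V-V_K\|_{L^q}\le Cq^3K^{-1/4}.$$
We also have the deterministic bounds $V_K\ge-C\log^2K$ and $V\ge-C\log^2R$. For large $t\le C\log^2R$, choose $\log K=c\sqrt t$ and $q=cK^{1/12}$. Markov's inequality gives $\mathbb P[V<-t]\le C\exp(-ce^{c\sqrt t})$, so $e^{-V}$ is uniformly integrable.

For fixed $K$, the variable $V_K$ converges in law to its continuum counterpart. Hence $\mathbb Ee^{-V}$ converges to the periodic $\Phi^4_2$ partition function with parameters $(a-\lim d,h)$. Let $L\to\infty$. The convergence in Theorem 1.3(i) is locally uniform by convexity, so $\limsup_RF_R\le F$.

*Step 3: the lower bound.* We use conditioning, as in [GRS76]. Fix $L$ and an orthonormal basis $f_1,f_2,\ldots\in C_c^\infty((0,L)^2)$ of $H^1_0$, with squared norm $\int f^2+|\nabla f|^2$. Fix $k$, and tile a very large torus by squares of side $LR^2$. In each square, consider the translates of the functions $J[f_j(\cdot/R^2)]$, $j\le k$.

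The Cameron–Martin product of $Jf$ and $Jf'$ for the field $\phi$ is
$$b^{-1}R^{-2}\sum_xf(x)\,[J(1-bJ)f'](x).$$
Thus, for large $R$, functions from different squares are orthogonal. Within a square, their Gram matrix tends to the identity.

Let $\bar\phi$ be the conditional mean of $\phi$ given the Gaussian variables associated with all these functions. Its restrictions to the squares are independent and identically distributed. Conditioning turns Wick powers of $\phi$ into Wick powers of $\bar\phi$. Apply the conditional Jensen inequality in (2.5) and let the torus grow. This gives
$$F_R\ge L^{-2}\log\mathbb E\exp\Big(-R^{-4}\sum_{x}\Big[:\!P_{a,h}(\bar\phi_x)\!:+\frac CR\big(\log^3R+\bar\phi_x^6\big)\Big]\Big),$$
where the sum runs over one square.

As $R\to\infty$, the exponent converges in law to $-\int:\!P_{a,h}(\sum_{j\le k}X_jf_j)\!:$, with $X_j$ independent standard Gaussians. This is a martingale in $k$, and its limit is the exponent of the Dirichlet theory. Two applications of Fatou's lemma, followed by Theorem 1.3(i), give $\liminf_RF_R\ge F$. $\square$

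### 2.2 Auxiliary spins

We turn to Proposition 2.2. From now on, constants may depend on $A$ and $\mu$. We work on a torus $\mathbb T$ whose side $N$ is sufficiently large in terms of $R$ and $h$, and kernels are periodized.

Let $\ell=\varepsilon R^2$, where $\varepsilon=\varepsilon(A,\mathcal J)>0$ will be fixed in the proof of Lemma 2.5. Take $N$ to be a multiple of $2\ell$. For each square $Q_i=\ell i+[0,2\ell)^2$, add a vertex $s_i$ carrying an Ising spin. This spin has no external field and is coupled with strength $\theta R^{-3}$ to each site of $Q_i$. Every site belongs to four squares. In this model, put
$$M(a,\theta,h)=RN^{-2}\sum_{x\in\mathbb T}\langle\sigma_x\rangle.$$
We always assume that $|a|\le A$ and $h+4\theta\le1$.

**Remark.** Correlations between distant sites are of order $R^{-2}$. For such sites, the two sides of (1.4) have orders $R^{-2}$ and $R^{-4}$, and the inequality is of no use unless $h$ is polynomially small in $R$. The auxiliary spins remove this mismatch, because their magnetization is of order $\theta$.

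We need three lemmas. The first gives a priori bounds.

**Lemma 2.3.** *For $x,y\in\mathbb T$, with $C$ independent of $\varepsilon$,*
$$\langle\sigma_x\rangle\le\frac CR,\qquad\langle Y_x^2\rangle\le\frac{c_R+C}{R^2},\qquad\langle\sigma_x\sigma_y\rangle\le\mathbf 1_{x=y}+g(x-y)+\frac C{R^2}.$$
*The same bounds hold after deleting any set of vertices.*

**Proof.** By Griffiths' inequality, we may restore deleted vertices, freeze the auxiliary spins to $+1$, and increase the parameters. It thus suffices to treat $(a,\theta,h)=(A,0,1)$. Write $G(x)=\langle\sigma_0\sigma_x\rangle$.

Proposition 2.1 and convexity bound the derivatives in (2.1). This gives the first claim, as well as $JG(0)\le(c_R+C)R^{-2}$. Since $0\le\hat J\le1$ and $\hat G\ge0$, we have $J_2G(0)\le JG(0)$. Hence
$$\big\langle(\beta J\sigma(0)+H)^2\big\rangle\le(c_R+C)R^{-2},\tag{2.6}$$
which implies the second claim.

For the third, let $\xi=(\beta J)^{1/2}\sigma+\zeta$, where $\zeta$ is an independent standard Gaussian vector. The density of $\xi$ is proportional to
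$$e^{-|\xi|^2/2}\prod_x\cosh\big((\beta J)^{1/2}\xi(x)+H\big).$$
Its Fisher information matrix is $1-\beta(1-\eta)J$, where $\eta=\mathbb E\tanh^2((\beta J)^{1/2}\xi(0)+H)$. By (2.6) and $J(0)\le CR^{-2}$, we have $\eta\le(c_R+C)R^{-2}$. So $\beta(1-\eta)\ge\gamma$ for some $\gamma=1-CR^{-2}\le b$.

The Cramér–Rao inequality gives $1+\beta\hat J\hat G\ge(1-\gamma\hat J)^{-1}$. In other words, $\beta JG-\sum_{n\ge1}\gamma^nJ_n$ is positive definite. It is therefore bounded by its value at $0$, which is at most
$$CR^{-2}+CR^{-2}\sum_n\frac{b^n-\gamma^n}n\le CR^{-2}.$$
Thus $\beta JG\le g+CR^{-2}$. Finally, (1.7) gives $G(x)\le\beta JG(x)+H$ for $x\ne0$. $\square$

The second lemma lowers the field. It is a quantitative form of Lebowitz's argument [Leb77] that the energy determines the even correlations.

**Lemma 2.4.** *Let $|a|\le A-1$, let $h$ be small, and suppose $M(a,0,h)\ge\mu/2$. Put $t=h^{1/20}$ and $h'=h^{5/4}$. Then*

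*(i) $M(a,2t,h')\ge M(a,0,h)-Ct$;*

*(ii) if $h\le R^{-40}$, then $M(a+t,0,h')\ge M(a,0,h)-Ct$.*

**Proof.** Consider parameters $a'\in[a,a+t]$ and $\theta\in[0,2t]$, and a vertex $o$, all to be chosen. Unprimed and primed expectations refer to the fields $h$ and $h'$. Set
$$D(u,v)=\langle\sigma_u\sigma_v\rangle-\langle\sigma_u\sigma_v\rangle'\ge0,\qquad\rho(v)=\frac{\langle\sigma_o\sigma_v\rangle'}{\langle\sigma_o\sigma_v\rangle}.$$
Note that $\rho(o)=1$. Apply (1.4) with $\sigma_S=\sigma_u\sigma_v$ and $\sigma_T=\sigma_o\sigma_v$, and then Griffiths' inequality:
$$|\rho(u)-\rho(v)|\le\frac{D(u,v)}{\langle\sigma_u\rangle\langle\sigma_v\rangle\langle\sigma_o\rangle^2}.\tag{2.7}$$

Let $k=h^{-3/4}$ and $\Lambda=[0,2k\ell)^2$. We claim that it suffices to show
$$\frac1{|\Lambda|}\sum_{x\in\Lambda}\rho(x)\ge1-Ckht^{-4}=1-Ct.\tag{2.8}$$
Indeed, $\langle\sigma_o\sigma_x\rangle\ge\langle\sigma_o\rangle' M(a,0,h)/R$ by Griffiths' inequality. By GHS, the magnetization at $o$ is concave in the field, so $\sum_{x\in\mathbb T}\langle\sigma_o;\sigma_x\rangle'\le R^3\langle\sigma_o\rangle'/h'$. Together with (2.8) and periodicity, these give
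$$(1-Ct)M(a,0,h)\le\frac R{|\Lambda|}\sum_{x\in\Lambda}\frac{\langle\sigma_o\sigma_x\rangle'}{\langle\sigma_o\rangle'}\le M(a',\theta,h')+\frac{R^4}{h'|\Lambda|}.$$
The last term is at most $Ch^{1/4}$. So (i) follows from (2.8) with $a'=a$, and (ii) follows from (2.8) with $\theta=0$.

Let $\Delta=R^4N^{-2}\log(Z/Z')$, where $Z,Z'$ are the two partition functions. By Lemma 2.3, $0\le\Delta\le Ch$.

For (i), take $a'=a$ and $o=s_0$. The derivative $\partial_\theta\Delta$ is $4R$ times the average of $D(x,s_i)$ over $x\in Q_i$, which does not depend on $i$. For some $\theta\in[t,2t]$, this average is therefore at most $Ch/(tR)$.

We have $\langle\sigma_x\rangle\ge c/R$, whence $\langle Y_{s_i}\rangle\ge ct$. Lemma 2.3 and $\|g\|_2\le C$ give $\langle Y_{s_i}^2\rangle\le Ct^2$. Thus $\langle\sigma_{s_i}\rangle\ge ct$ by (1.7), and (2.7) yields
$$\frac1{|Q_i|}\sum_{x\in Q_i}|\rho(x)-\rho(s_i)|\le Cht^{-4}.$$
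Neighboring squares share half of their sites, so $|\rho(s_i)-\rho(s_j)|\le Cht^{-4}$ when $|i-j|=1$. Summing along paths of at most $4k$ steps proves (2.8).

For (ii), take $\theta=0$ and $o=0$. We have $\partial_{a'}\Delta=\frac12bR^2\sum_yJ(y)D(0,y)$. Also $J(y)\ge cR^{-2}$ for $|y|=1$, since $\mathcal J(0)>0$. Hence, for some $a'\in[a,a+t]$, all nearest neighbors satisfy $D(x,y)\le Ch/t$. By (2.7), $|\rho(x)-\rho(y)|\le CR^4h/t$. So $\rho\ge1-CR^6kh/t$ on $\Lambda$. Since $R^6\le t^{-3}$, this proves (2.8). $\square$

The third lemma trades the auxiliary spins for a change of temperature, in the manner of the enhancement inequalities of Aizenman and Grimmett [AG91].

**Lemma 2.5.** *If $\varepsilon$ is small enough, then for $h\ge R^{-50}$,*
$$\partial_\theta M\le C\theta\big(h^{-1/100}\,\partial_aM+1\big).$$

We postpone its proof and first deduce the proposition.

**Proof of Proposition 2.2.** If $h\le R^{-40}$, use Lemma 2.4(ii). Otherwise $h'=h^{5/4}\ge R^{-50}$. Integrate Lemma 2.5 at field $h'$ along the curve
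$$\theta\mapsto\Big(a+\tfrac C2h^{-1/80}(4t^2-\theta^2),\ \theta\Big),\qquad0\le\theta\le2t.$$
This gives
$$M(a,2t,h')\le M\big(a+Ch^{7/80},0,h'\big)+Ct^2,$$
which we combine with Lemma 2.4(i). In both cases, for small $h$,
$$M\big(a+h^{1/30},0,h'\big)\ge M(a,0,h)-h^{1/30}.$$
Let $N\to\infty$. The magnetizations converge because both fields are positive. $\square$

An induction that lowers a ghost field while sprinkling by summable amounts also appears in the work of Easo and Hutchcroft on locality for Bernoulli percolation [EH23].

### 2.3 Removing the auxiliary spins

**Proof of Lemma 2.5.** We express both derivatives through the magnetization outside a random current cluster. We then compare its values at different sites using a random walk that avoids the cluster.

*Step 1: the two derivatives.* Let $\mathbf E^{uv}$ be the expectation for the sum of two independent currents with sources $\{u\}\triangle\{v\}$ and $\emptyset$. Let $\mathsf C_u$ be the cluster of $u$ in this sum. Write $\langle\cdot\rangle_{\setminus\mathsf C}$ for the model with the vertices of $\mathsf C$ deleted, deleted spins being read as $0$.

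By the switching lemma, $\langle\sigma_o;\sigma_u\sigma_v\rangle$ is the normalized weight of pairs of currents with sources $\{o\}\triangle\{u\}\triangle\{v\}\triangle\{\mathfrak g\}$ and $\emptyset$ such that $\mathfrak g\notin\mathsf C_o$. In such a pair, $\mathsf C_o$ contains exactly one of $u,v$. Conditioning on $\mathsf C_o$ or on $\mathsf C_{\mathfrak g}$, as in [AF86], gives
$$\langle\sigma_o;\sigma_u\sigma_v\rangle=\Psi_o(u,v)+\Psi_o(v,u),$$
where
$$\Psi_o(u,v)=\langle\sigma_o\sigma_u\rangle\,\mathbf E^{ou}\big[\mathbf 1_{\mathfrak g\notin\mathsf C_u}\langle\sigma_v\rangle_{\setminus\mathsf C_u}\big]=\langle\sigma_v\rangle\,\mathbf E^{v\mathfrak g}\big[\langle\sigma_o\sigma_u\rangle_{\setminus\mathsf C_{\mathfrak g}}\big].$$
Apply the first inequality of (1.7) at $s_i$ inside each of these two expressions. For $o,x\in\mathbb T$, we get
$$\Psi_o(x,s_i)\le\frac\theta{R^3}\sum_{z\in Q_i}\Psi_o(x,z),\qquad\Psi_o(s_i,x)\le\frac\theta{R^3}\sum_{z\in Q_i}\Psi_o(z,x).$$

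Define a finite measure $\nu_x$ on sets $\mathsf C$, and a function $U=U_{\mathsf C}$ on $\mathbb T$, by
$$\nu_x[f]=\sum_{o\in\mathbb T}\langle\sigma_o\sigma_x\rangle\,\mathbf E^{ox}\big[\mathbf 1_{\mathfrak g\notin\mathsf C_x}f(\mathsf C_x)\big],\qquad U(z)=\langle\sigma_z\rangle_{\setminus\mathsf C}.$$
Let $Q(x)$ be the union of the four squares containing $x$. The preceding relations give
$$\partial_aM=\frac b{RN^2}\sum_x\nu_x[JU(x)],\qquad\partial_\theta M\le\frac{8\theta}{RN^2}\sum_xR^{-4}\sum_{z\in Q(x)}\nu_x[U(z)].$$
It is thus enough to prove, for each $x$, that
$$R^{-4}\sum_{z\in Q(x)}\nu_x[U(z)]\le Ch^{-1/100}\,\nu_x[JU(x)]+CR.\tag{2.9}$$

*Step 2: the cluster is sparse.* For $\lambda:\mathbb T\to[0,\infty)$, put
$$\lambda(\mathsf C)=\sum_{y\in\mathsf C\cap\mathbb T}\lambda_y,\qquad\|\lambda\|=\|\lambda\|_2+R^{-2}\|\lambda\|_1.$$
We claim that, for some $c_0>0$ independent of $\varepsilon$,
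$$\|\lambda\|\le c_0\quad\Longrightarrow\quad\nu_x\big[e^{\lambda(\mathsf C)}\big]\le CR^2/h.\tag{2.10}$$

In a pair of currents counted by $\nu_x$, add one unit to the first current on the edge $o\mathfrak g$. The weight is multiplied by $H$, and the sources become $\{x,\mathfrak g\}$. This map is injective: among the vertices joined to $x$ without passing through $\mathfrak g$, only $o$ carries current to the ghost. Therefore
$$H\,\nu_x\big[e^{\lambda(\mathsf C)}\big]\le\langle\sigma_x\rangle\,\mathbf E^{x\mathfrak g}\big[e^{\lambda(\mathsf C_{\mathfrak g})}\big].$$
Let $\alpha_y=e^{\lambda_y}-1\le2\lambda_y$, and expand $\prod_y(1+\alpha_y\mathbf 1_{y\in\mathsf C_{\mathfrak g}})$. The switching lemma gives $\langle\sigma_x\rangle\mathbf E^{x\mathfrak g}[\mathbf 1_{S\subset\mathsf C_{\mathfrak g}}]\le\langle\sigma_x\sigma_S\rangle\langle\sigma_S\rangle$, so
$$H\,\nu_x\big[e^{\lambda(\mathsf C)}\big]\le\sum_{S\subset\mathbb T}\langle\sigma_x\sigma_S\rangle\langle\sigma_S\rangle\prod_{y\in S}\alpha_y.$$

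Let $X,X'$ be independent centered Gaussian vectors on $\mathbb T\cup\{\mathfrak g\}$ with covariance $G(u,v)=\langle\sigma_u\sigma_v\rangle$. All their moments are nonnegative. We apply (1.5), treating the ghost as an ordinary spin and appending it to odd products. The last sum is then at most
$$\mathbb E\Big[X_x(X_{\mathfrak g}+X'_{\mathfrak g})\,e^{\sum_y\alpha_yX_yX'_y}\Big]=\det\big(1-(G\alpha)^2\big)^{-1/2}\sum_{j\ge0}\big[(G\alpha)^jG\big](x,\mathfrak g).$$
Here $\alpha$ is a diagonal matrix with $\alpha_{\mathfrak g}=0$. By Lemma 2.3, $\|g\|_2\le C$ and the Cauchy–Schwarz inequality,
$$\max_{u\in\mathbb T}\sum_yG(u,y)\alpha_y\le C\|\lambda\|,\qquad\operatorname{tr}(G\alpha)^2\le C\|\lambda\|^2.$$
For small $c_0$, both quantities are at most $1/4$. The Gaussian integral then converges, the determinant factor is bounded, and the series is at most $2\max_{y\in\mathbb T}\langle\sigma_y\rangle\le C/R$. Since $H=hR^{-3}$, this proves (2.10).

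*Step 3: a Harnack inequality off a sparse set.* Fix $\mathsf C$, let $\chi$ be the indicator of $\mathbb T\setminus\mathsf C$, and let $q=J(1-\chi)$ be the local density of $\mathsf C$. For $y\notin\mathsf C$, (1.7) and Lemma 2.3 give
$$U(y)\ge\beta\Big(1-\frac{c_R+C}{R^2}\Big)\big(JU(y)-J(0)U(y)\big).$$
The term $c_R$ cancels against the one in $\beta$. Since $J(0)\le CR^{-2}$, we obtain
$$U\ge\gamma\chi w,\qquad\text{where }w=JU\text{ and }\gamma=1-CR^{-2}.\tag{2.11}$$

Let $n=\varepsilon^2R^2$. Call $\mathsf C$ *sparse* if $q\le q_0$ on the support of $J_{n+2}(\cdot-x)$, where $q_0=q_0(\mathcal J)$ is small. Assume that $\mathsf C$ is sparse, and let $y$ be in the support of $J_n(\cdot-x)$.

By (2.11), $w\ge\gamma^2J\chi J\chi JU$. The kernel of $J\chi J\chi J$ at $(y,v)$ is at least
$$J_3(v-y)-CR^{-2}\big(q(y)+q(v)\big).$$
Since $\mathcal J$ is positive near $0$, the function $\mathcal J^{*3}$ is bounded below on the support of $\mathcal J^{*2}$. For small $q_0$, the kernel is therefore at least $cR^{-2}$ whenever $J_2(v-y)>0$. It follows that $w(z)\le C_1w(y)$ whenever $J(z-y)>0$, with $C_1=C_1(\mathcal J)$. Using (2.11) once more,
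$$w(y)\ge\gamma J(\chi w)(y)\ge\gamma Jw(y)-C_1q(y)w(y),$$
and so $w(y)\ge\gamma e^{-C_1q(y)}Jw(y)$.

Let $(S_j)$ be the random walk from $x$ with step law $J$. Iterating the last inequality gives
$$JU(x)\ge\gamma^n\,\mathbb E\Big[e^{-C_1\sum_{j<n}q(S_j)}\,U(S_n)\Big].$$
We have $\gamma^n\ge c$. By (1.3), $J_n(z-x)\ge c/(nR^2)$ for $z\in Q(x)$, with $c$ independent of $\varepsilon$. Jensen's inequality, applied conditionally on $S_n=z$, now yields
$$JU(x)\ge cR^{-4}\sum_{z\in Q(x)}e^{-\lambda^z(\mathsf C)}U(z)\tag{2.12}$$
for sparse $\mathsf C$, where
$$\lambda^z_y=C_1\sum_{j<n}\mathbb E\big[J(y-S_j)\,\big|\,S_n=z\big].$$

*Step 4: conclusion.* By (1.3), the conditional law of $S_j$ given $S_n=z$ is at most $CJ_j(\cdot-x)$ for $j\le n/2$, and at most $CJ_{n-j}(\cdot-z)$ for $j\ge n/2$. Consequently,
$$\|\lambda^z\|_2^2\le C\sum_{i,j=1}^nJ_{i+j}(0)\le\frac{Cn}{R^2}=C\varepsilon^2,\qquad\|\lambda^z\|_1=C_1\varepsilon^2R^2,$$
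with constants independent of $\varepsilon$. We now fix $\varepsilon$ so that $\|100\lambda^z\|\le c_0$. Then (2.10) and Markov's inequality give
$$\nu_x\big[e^{\lambda^z(\mathsf C)}>h^{-1/100}\big]\le CR^2.$$
Next, apply (2.10) to $\lambda=cR\,J(\cdot-y)$ with $c$ small. A union bound over the $O(R^6)$ relevant sites $y$ gives
$$\nu_x[\mathsf C\text{ is not sparse}]\le CR^8h^{-1}e^{-cR}\le CR^2,$$
where we used $h\ge R^{-50}$.

Since $U\le C/R$ by Lemma 2.3, these two exceptional events contribute at most $CR$ to the left side of (2.9). By (2.12), the rest is at most $Ch^{-1/100}\nu_x[JU(x)]$. This proves (2.9) and the lemma. $\square$
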